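# Equivalence, tensorization and globalization of curvature-dimension conditions with variable curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a lower semi-continuous function on a metric measure space and let $1<N<\infty$. We prove that Ketterer's curvature-dimension condition $CD(k,N)$ is equivalent to its reduced version $CD^*(k,N)$, to a Brunn–Minkowski inequality for midpoints of short transports, and to a weighted density bound along whole geodesics. No non-branching assumption is made. We deduce that $CD(k,N)$ tensorizes for arbitrary factors, and that it has the local-to-global property on essentially non-branching spaces.

## 1. Introduction

The condition $CD(K,N)$ of Lott, Sturm and Villani [LV, St] expresses a constant lower Ricci bound through optimal transport. Ketterer [Ke] extended it to bounds given by a lower semi-continuous function $k$. His distortion coefficient $\sigma_N^+(t,\gamma)$ along a geodesic $\gamma$ of length $|\gamma|$ solves
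$$u''+\tfrac1N\,k(\gamma_t)\,|\gamma|^2\,u=0,\qquad u(0)=0,\quad u(1)=1, \tag{1.1}$$
and $\sigma_N^-$ solves the same equation with the boundary values exchanged. These coefficients define the reduced condition $CD^*(k,N)$, which for constant $k$ is due to Bacher and Sturm [BS]. The condition $CD(k,N)$, from which the sharp comparison theorems of [Ke] are derived, uses the larger coefficients
$$\tau_N^-=(1-t)^{\frac1N}(\sigma^-_{N-1})^{1-\frac1N},\qquad \tau_N^+=t^{\frac1N}(\sigma^+_{N-1})^{1-\frac1N}.$$

Ketterer proved that $CD(k,N)$ tensorizes if the factors are non-branching [Ke, Theorem 7.4], following [BS, DS]. He proved the local-to-global property for non-branching spaces, but only for the reduced condition [Ke, Theorem 8.3].

For constant $k$ and essentially non-branching spaces, Cavalletti and Milman [CMi] closed the gap between the two conditions (see [Li] for infinite measures). For variable $k$ on such spaces, $CD^*(k,N)$ is equivalent to an entropic condition [Ke2], and $CD(k,N)$ localizes to transport rays [CNR]. We know of no result that derives $CD(k,N)$ from $CD^*(k,N)$ for variable $k$, even in the non-branching case. Branching, moreover, does occur in an essential way in $CD$ spaces [Ma].

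We prove the following, for every lower semi-continuous $k$.

- On every metric measure space and for every $N\in(1,\infty)$, the conditions $CD^*(k,N)$ and $CD(k,N)$ are equivalent. Both already follow from a volume estimate for midpoints of short transports (Theorem 3.2).
- Both are equivalent to the existence, between $\rho_0m$ and $\rho_1m$, of one optimal plan $\Pi$ such that for all $t\in(0,1)$
$$(e_t)_\#(J_t\Pi)\le m,\qquad J_t(\gamma)=\Big[\tau_N^-(t,\gamma)\rho_0(\gamma_0)^{-\frac1N}+\tau_N^+(t,\gamma)\rho_1(\gamma_1)^{-\frac1N}\Big]^N. \tag{1.2}$$
On branching spaces this replaces the pointwise inequality of [Ke, Proposition 7.2].
- A finite product of arbitrary $CD(k_i,N_i)$ spaces satisfies $CD(\min_i k_i,\sum_iN_i)$ (Theorem 8.1).
- On essentially non-branching spaces $CD_{loc}(k,N)$ implies $CD(k,N)$ (Theorem 9.1). By Rajala's example [Ra3], this hypothesis cannot be dropped.

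For constant $k$ one can build good geodesics in branching spaces by repeatedly inserting midpoints [Ra1, Ra2]. For variable $k$ the coefficients depend on the whole geodesic. Each insertion reconnects pieces of different geodesics, and so changes the inequality to be proved. We therefore choose all intermediate points at once, as an equilibrium of a game, and bound the resulting densities by a discrete maximum principle.

Several ingredients come from earlier work. The midpoint condition is a relative of the strong Brunn–Minkowski inequality of [MPR]. Lemma 4.2 follows Rajala's construction [Ra1, Ra2]. The gain of one dimension by optimizing the lengths of two intervals is taken from [CS, CMo]. Slicing by level sets of a Kantorovich potential, and the use of its second time derivative, are from [Ca, CMi]. We need only one slicing, because the longitudinal factor has only to lie above its chord.

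Section 2 fixes notation. Section 3 states the equivalence theorem, which is proved in Sections 3 to 7. Sections 8 and 9 treat tensorization and globalization.

## 2. Preliminaries

Throughout, $(X,d)$ is a proper geodesic space, $m$ is a locally finite measure with full support, and $k:X\to\mathbb R$ is lower semi-continuous. For $CD$ and $CD^*$ spaces this is no restriction after passing to the support [Ke, Theorem 5.3, Remark 8.2].

An *optimal plan* is a finite measure $\Pi$ on geodesics whose endpoint coupling is optimal for $d^2$. We write $e_t(\gamma)=\gamma_t$ and $\mu_t=(e_t)_\#\Pi$. A pair $\mu_0,\mu_1$ is *$r$-short* if all its optimal plans are concentrated on $\{|\gamma|\le r\}$. We use gluing of measures along a common marginal, and measurable selection, without further comment.

For continuous $k$, the coefficients $\sigma^\pm_N$ are $+\infty$ if (1.1) has no solution that is positive on $(0,1]$. In general they are defined by monotone approximation of $k$ from below. By [Ke, Section 3, Corollary 4.2], they are monotone in $k$ and lower semi-continuous in $\gamma$, and for $N'\ge N$
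$$\sigma^+_N\le\tau^+_N,\qquad (\tau^+_{N'})^{N'}\le(\tau_N^+)^N\,t^{N'-N}. \tag{2.1}$$
The same holds for the minus sign, with $1-t$ in place of $t$.

**Definition 2.1** ([Ke]; see also [CNR]). $X$ satisfies $CD(k,N)$ if any two probability measures $\rho_0m,\rho_1m$ with bounded support are joined by an optimal plan $\Pi$ with $\mu_t=\rho_tm$ and
$$\int\rho_t^{1-\frac1{N'}}dm\ \ge\ \int\Big[\tau^-_{N'}\rho_0(\gamma_0)^{-\frac1{N'}}+\tau^+_{N'}\rho_1(\gamma_1)^{-\frac1{N'}}\Big]d\Pi$$
for all $t$ and all $N'\ge N$. Replacing $\tau$ by $\sigma$ gives $CD^*(k,N)$. The local conditions require this only for measures supported in a suitable neighbourhood of each point.

For $p>0$ put
$$M_p(\alpha,\beta)=\Big(\frac{\alpha^{1/p}+\beta^{1/p}}2\Big)^p .$$
This function is $1$-homogeneous, non-increasing in $p$, and concave if $p\ge1$.

Given a $1$-Lipschitz function $v$, write $x\prec y$ if $v(y)-v(x)=d(x,y)$. The bound $d(x,y)\ge|v(y)-v(x)|$ and the uniqueness of optimal couplings on $\mathbb R$ give the following well-known fact.

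**Lemma 2.2.** Suppose that, for a coupling, $x\prec y$ almost surely and $v(y)$ is a non-decreasing function of $v(x)$. Then the coupling is optimal for $d^2$. Every optimal coupling of the same marginals has these two properties, with the same function.

## 3. A midpoint condition

**Definition 3.1.** $X$ satisfies $\mathrm{Mid}(k,N)$ if for every compact $C$ and every continuous $\kappa<k$ there is $r>0$ with the following property. Let $\mu_0,\mu_1$ be an $r$-short pair of probability measures on $C$ with $\alpha\mu_0\le m$ and $\beta\mu_1\le m$, where $\alpha>0$ and $\beta\ge0$. If a Borel function $h\ge0$ satisfies
$$h(\gamma_{1/2})\ge\exp\big(-\kappa(\gamma_{1/2})|\gamma|^2/8\big)$$
almost everywhere for every optimal plan from $\mu_0$ to $\mu_1$, then $\int h\,dm\ge M_N(\alpha,\beta)$.

Clearly $\mathrm{Mid}(k,N)$ implies $\mathrm{Mid}(k,N')$ for $N'\ge N$.

**Theorem 3.2.** For $N\in(1,\infty)$ the following are equivalent.

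- (i) $CD(k,N)$.
- (ii) $CD^*(k,N)$.
- (iii) $\mathrm{Mid}(k,N)$.
- (iv) Any two absolutely continuous probability measures with bounded support are joined by an optimal plan that satisfies (1.2) for all $t\in(0,1)$.

The implication (iii)⇒(iv) is the content of Propositions 6.1 and 7.1. We prove the others now.

*Proof of (iv)⇒(i)⇒(ii).* Since $J_t>0$, (1.2) gives $\mu_t=\rho_tm$ and $\rho_t(z)\,\mathbb E[J_t\mid\gamma_t=z]\le1$. By Jensen's inequality, $\int\rho_t^{1-1/N'}dm\ge\int J_t^{1/N'}d\Pi$. Hölder's inequality and (2.1) give
$$J_t^{1/N'}\ge\tau^-_{N'}\rho_0^{-1/N'}+\tau^+_{N'}\rho_1^{-1/N'}.$$
This proves (i), and (ii) follows from (2.1). ∎

*Proof of (ii)⇒(iii).* **1.** Each pair in Definition 3.1 has an optimal plan with
$$\int\rho^{1-\frac1N}dm\ \ge\ \int\Big[\sigma_N^-(\tfrac12,\gamma)\,\alpha^{\frac1N}+\sigma_N^+(\tfrac12,\gamma)\,\beta^{\frac1N}\Big]d\Pi, \tag{3.1}$$
where $\rho m$ is the absolutely continuous part of $\mu_{1/2}$. For $\beta>0$ this follows from (ii). For $\beta=0$, approximate $\mu_1$ by absolutely continuous measures. Under weak convergence the left side is upper semi-continuous and the right side is lower semi-continuous.

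**2.** Write $\kappa$ for $\kappa(\gamma_{1/2})$. There are $\eta,r>0$ such that $k\ge\kappa+2\eta$ along every geodesic of length at most $r$ that starts in $C$. For small $r$, comparison with constant curvature gives $2\sigma_N^\pm(\frac12,\gamma)\ge\exp((\kappa+\eta)|\gamma|^2/8N)$. By (3.1) and the inequalities of Jensen and Hölder,
$$M_N(\alpha,\beta)\exp\int\frac{(\kappa+\eta)|\gamma|^2}{8}d\Pi\ \le\ \Big(\int\rho^{1-\frac1N}dm\Big)^N\le\ \int h\,dm\ \Big(\int e^{\frac{\kappa|\gamma|^2}{8(N-1)}}d\Pi\Big)^{N-1}.$$
The last factor is at most $\exp\int(\kappa/8+O(r^2))|\gamma|^2d\Pi$. So $\int h\,dm\ge M_N(\alpha,\beta)$ if $r$ is small. ∎

## 4. Re-routing of transport plans

Let $T\subset X^3$ be compact and *closed under switching*: if $(x,z,y)$ and $(x',z,y')$ lie in $T$, so does $(x,z,y')$. Let $T(A,B)$ be the set of all $z$ with $(x,z,y)\in T$ for some $x\in A$ and $y\in B$.

A *weighted plan* is a compactly supported finite measure $P$ on $T\times[0,\infty)^2$, with coordinates $(x,z,y,J_-,J_+)$. It is *feasible* if $x_\#(J_-P)\le m$ and $y_\#(J_+P)\le m$. A *re-routing* of $P$ is a weighted plan with the same laws of $(x,J_-)$ and of $(y,J_+)$.

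Given a locally finite measure $\tilde m$ and $M=M_p$, consider the inequality
$$\tilde m(T(A,B))\ \ge\int_{\{x\in A,\ y\in B\}}M(J_-,J_+)\,dP\qquad\text{for all compact }A,B. \tag{4.1}$$

**Lemma 4.1.** (a) If every re-routing of $P$ satisfies (4.1), then some re-routing $P'$ satisfies $z_\#(M(J_-,J_+)P')\le\tilde m$.

(b) Let $p\ge1$. If (4.1) holds for all feasible plans with constant positive weights, then it holds for all feasible plans whose weights are bounded away from $0$.

*Proof.* (a) Restrict $\tilde m$ to the compact set of middle points of $T$. Let $h>0$ be continuous, and let $P'$ minimize $\int\log h(z)$ among re-routings. This is a transport problem for the lower semi-continuous cost $\min\{\log h(z):(x,z,y)\in T\}$. By duality [Vi, Theorem 5.10] there are continuous $a,b$ with $a(x)+b(y)\le\log h(z)$ on $T$, for which $\int(\log h-a-b)\,dP'$ is arbitrarily small.

Let $a^*(z)$ and $b^*(z)$ be the maxima of $a(x)$ and $b(y)$ over triples through $z$. By switching, $a^*+b^*\le\log h$, and $z\in T(\{a\ge s\},\{b\ge t\})$ exactly when $s\le a^*(z)$ and $t\le b^*(z)$. Integrating (4.1) against $e^{s+t}ds\,dt$ gives $\int h\,d\tilde m\ge\int e^{a+b}M\,dP'$. Hence $\int h\,d\tilde m\ge\int hM\,dP'$. The re-routings form a compact convex set, so by the minimax theorem one $P'$ works for all $h$.

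(b) Replace $T$ by $T\cap(A\times X\times B)$ and restrict $P$ to it. We may assume $P\ne0$. Let the probability measure $P^*$ on $T$ minimize the sum of the Boltzmann entropies of its end marginals $\rho_-m$ and $\rho_+m$, and let $c$ be the minimum.

The first variation gives $\int\log(\rho_-(x)\rho_+(y))\,dQ\ge c$ for every probability measure $Q$ on $T$ with bounded end densities. Applying this to restrictions, we find
$$\rho_-(x)\rho_+(y)\ge e^c\quad Q\text{-a.e. for all such }Q,\qquad \rho_-(x)\rho_+(y)=e^c\quad P^*\text{-a.e.} \tag{4.2}$$

Fix $\theta>1$ and let $P_j^*$ be the restriction of $P^*$ to $\{\theta^j\le\rho_-<\theta^{j+1}\}$. It is feasible with the constant weights $\theta^{-j-1}$ and $e^{-c}\theta^j$. Re-route it by (a).

The resulting middle marginals are mutually singular. Otherwise, for some $j<l$, switching would produce a nonzero $Q$ with bounded end densities on which $\rho_-(x)<\theta^{j+1}$ and $\rho_+(y)\le e^c\theta^{-l}$, contrary to (4.2). Summing over $j$ and letting $\theta\downarrow1$ gives
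$$\tilde m(T(A,B))\ge\int M(1/\rho_-,1/\rho_+)\,dP^*.$$

Put $t_-(x)=e^{-c}\rho_-(x)^2$ and $t_+(y)=e^c\rho_+(y)^{-2}$. Define $F=\partial_1M(1,t_-)$ on $\{\rho_->0\}$ and $G=\partial_2M(1,t_+)$ on $\{\rho_+>0\}$, and extend both by zero. By (4.2), $t_-\ge t_+$ holds $P$-a.e., and $t_-=t_+=\rho_-/\rho_+$ holds $P^*$-a.e.

Since $M$ is concave and $\partial_1M(1,\cdot)$ is non-decreasing, $M(J_-,J_+)\le F(x)J_-+G(y)J_+$ holds $P$-a.e. Feasibility and Euler's identity now give
$$\int M\,dP\le\int(F+G)\,dm=\int\Big(\frac F{\rho_-}+\frac G{\rho_+}\Big)dP^*=\int M(1/\rho_-,1/\rho_+)\,dP^*.\qquad∎$$

In the rest of this section $X$ satisfies $\mathrm{Mid}(k,N)$ with $N>1$.

**Lemma 4.2.** For every compact $C$ there is $r_0>0$ such that each $r_0$-short pair on $C$ with $\mu_0\le\Lambda m$ has an optimal plan with $\mu_t\le\Lambda(1-t)^{-2N}m$ for all $t\in[0,1)$.

*Proof.* Let $C'$ be the closed $1$-neighbourhood of $C$. Fix a continuous $\kappa<k$ and $K>0$ with $\kappa\ge-8K$ on $C'$. Let $r$ be given by Definition 3.1 for $C'$.

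Consider an $\ell$-short pair, $\ell\le r$, whose optimal plans stay in $C'$ and which has the density bounds $1/\alpha$ and $1/\beta$. Let $\varphi(x)+\psi(y)\le d^2(x,y)$ be Kantorovich potentials on the two supports. The set
$$T=\{2d^2(x,z)+2d^2(z,y)=\varphi(x)+\psi(y)\}$$
is closed under switching and carries all optimal plans.

An optimal plan between the marginals of a part of an optimal plan can be completed by the remaining part. So these marginals again form an $\ell$-short pair whose plans are carried by $T$. Definition 3.1 with $h=e^{K\ell^2}1_{T(A,B)}$ therefore gives (4.1). By Lemma 4.1(a) there is a midpoint with density at most $e^{K\ell^2}/M_N(\alpha,\beta)$.

Choose $r_0\le\min(r,1)$ with $Kr_0^2\le1/5$, and insert such midpoints dyadically. Consecutive measures $\mu_s,\mu_{s'}$ form an $(s'-s)r_0$-short pair, because their optimal plans extend to optimal plans from $\mu_0$ to $\mu_1$. The function $f(t)=(1-t)^2$ satisfies
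$$\tfrac12\big(f(s)+f(s')\big)=f(\tfrac{s+s'}2)+\tfrac14(s'-s)^2\ \ge\ e^{(s'-s)^2/5}f(\tfrac{s+s'}2).$$
By induction, $f(t)^N\mu_t\le\Lambda m$ for dyadic $t$. The bound passes to all $t$ by continuity. ∎

The next lemma gains one dimension.

**Lemma 4.3.** Let $C$ be compact and $\kappa<k$ continuous. There is $\delta_0>0$, and for each $\eta\in(0,\frac14)$ there is $\varepsilon_0>0$, with the following property. For $\delta\le\delta_0$, $\varepsilon\le\varepsilon_0$ and a $1$-Lipschitz $v$, let $T$ consist of the triples $x\prec z\prec y$ with $x,y\in C$ and
$$|v(x)+\delta|\le(1+\eta)\varepsilon\delta,\qquad|v(z)|\le(1-\eta)\varepsilon\delta,\qquad|v(y)-\delta|\le(1+\eta)\varepsilon\delta .$$
Then every feasible plan with constant positive weights satisfies (4.1) with $M=M_{N-1}$ and $\tilde m=(1+3\eta)e^{-\kappa\delta^2/2}m$.

*Proof.* We may assume that $P$ is a probability measure with weights $\alpha,\beta$, and that $x\in A$ and $y\in B$ almost surely.

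Let $x'$ be the point at distance $\delta/2$ from $x$ on a geodesic to $z$. By Lemma 2.2, every optimal plan between the laws of $x$ and $x'$ moves by exactly $\delta/2$ along $\prec$. Replace this segment by the plan from Lemma 4.2, and do the same at $y$, backwards. Gluing yields a random geodesic $c$ from $A$ to $B$, which we parametrize so that $v(c(s))=s$.

For $0\le s\le8\varepsilon\delta$, the law of $c(v(x)+s)$ is at most $(1-16\varepsilon)^{-2N}m/\alpha$, and it is concentrated on $\{|v-s+\delta|\le(1+\eta)\varepsilon\delta\}$. Integrating in $s$, we get for every Borel set $E$
$$\int_{-\delta+2\varepsilon\delta}^{-\delta+6\varepsilon\delta}\mathbb P(c(s)\in E)\,ds\ \le\ 2(1+\eta)\varepsilon\delta\,(1-16\varepsilon)^{-2N}\,\frac{m(E)}\alpha. \tag{4.3}$$
The symmetric estimate holds at the other end.

Let $L_\pm>0$ with $L_-+L_+=2$. Let $\xi$ be independent of $c$ and uniform in $[-(1-\eta)\varepsilon\delta,(1-\eta)\varepsilon\delta]$. Put
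$$\tilde x=c(-\delta+4\varepsilon\delta+L_-\xi),\qquad\tilde y=c(\delta-4\varepsilon\delta+L_+\xi).$$
By (4.3) their densities are at most $b/(L_-\alpha)$ and $b/(L_+\beta)$, where $b=\frac{1+\eta}{1-\eta}(1-16\varepsilon)^{-2N}$.

By Lemma 2.2, every optimal plan between these laws moves along $\prec$ by $2\delta+O(\varepsilon\delta)$, and its midpoints lie in $T(A,B)$. Definition 3.1 gives
$$b\,(1+O(\varepsilon))\int_{T(A,B)}e^{-\kappa\delta^2/2}dm\ \ge\ M_N(L_-\alpha,L_+\beta).$$
For $L_-/L_+=(\alpha/\beta)^{1/(N-1)}$ the right side equals $M_{N-1}(\alpha,\beta)$. Finally, $b(1+O(\varepsilon))\le1+3\eta$ for small $\varepsilon$. ∎

## 5. Transport along a $1$-Lipschitz function

In this section $X$ satisfies $\mathrm{Mid}(k,N)$ with $N>2$, and $M=M_{N-1}$. Fix a continuous $\kappa<k$, a compact set $C_0$ and $R>0$. Let $C$ be a closed ball that contains all geodesics between points of the closed $2R$-neighbourhood of $C_0$.

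For a $1$-Lipschitz $u$ and $n\delta\le R$, put
$$W_i=\{z\in C:|u(z)-i\delta|\le\varepsilon\delta\},\qquad\Omega=W_0\times\dots\times W_n\times I^2 .$$
Here $I\subset(0,\infty)$ is a compact interval, and the coordinates are $(z_0,\dots,z_n,Y_0,Y_n)$. The *excess* of a chain is
$$E=\sum_{i=1}^n d(z_{i-1},z_i)-u(z_n)+u(z_0)\ \ge0 .$$

**Proposition 5.1.** There is $\delta_0>0$, and for each $\eta\in(0,1)$ there is $\varepsilon_0>0$, such that the following holds for $\delta\le\delta_0$, $\varepsilon\le\varepsilon_0$ and every $u$. Let $Y_1,\dots,Y_{n-1}$ be positive continuous functions on $\Omega$ with
$$(1+\eta)\,Y_i\le e^{\kappa(z_i)\delta^2/2}M(Y_{i-1},Y_{i+1}) \tag{5.1}$$
on all chains whose steps have length at most $2\delta$. Let $P^0$ be a finite measure on $\{E=0,\ z_0\in C_0\}$ with $(z_i)_\#(Y_iP^0)\le m$ for $i=0,n$.

Then there is a measure $P$ on $\{E=0\}$, with the same laws of $(z_0,Y_0)$ and $(z_n,Y_n)$ as $P^0$, such that $(z_i)_\#(Y_iP)\le m$ for all $i$.

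The point is that each $Y_i$ may depend on the whole chain.

*Proof.* Put $q=\frac1{N-1}$ and $r=\frac q{1-q}$. We use two large parameters $p$ and $\lambda$, with $s:=pr>1$. We let $\lambda\to\infty$ first, and $o(1)$ refers to this limit.

Let $\chi$ be a continuous function of $E$ with values in $[0,1]$, equal to $1$ for $E\le\lambda^{-1/2}$ and to $0$ for $E\ge2\lambda^{-1/2}$. For large $\lambda$, chains with $\chi>0$ have steps of length at most $2\delta$. Write $\nu_i=(z_i)_\#(\chi Y_iP)$.

**1.** *An equilibrium.* One player chooses a measure $P$ on $\Omega$ with the prescribed end laws, and maximizes
$$\int\Big[\sum_{0<i<n}g_i(z_i)-\lambda E\Big]dP .$$
The other chooses $3\lambda$-Lipschitz functions $g_i:W_i\to[0,1]$, and maximizes
$$\sum_{0<i<n}\Big[\int_{W_i}\frac{g_i^{1-1/s}}{1-1/s}\,dm-\int g_i\,d\nu_i\Big].$$
The strategy sets are compact and convex. Each payoff is jointly continuous and concave in the player's own variable. By the Kakutani–Fan–Glicksberg theorem [Gl] there is a pair $(P,g)$ of mutual best responses. Comparison with $P^0$ gives $\lambda\int E\,dP\le nP^0(\Omega)$, so $P(\chi<1)=o(1)$.

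For a chain in $\operatorname{supp}P$, moving $z_i$ cannot increase the first integrand. Hence $g_i(z)\le g_i(z_i)+2\lambda d(z,z_i)$ on $W_i$. The function
$$\tilde g_i=1\wedge\min_{\operatorname{supp}P}\big[g_i(z_i)+2\lambda d(\cdot,z_i)\big]$$
dominates $g_i$ and agrees with it $\nu_i$-a.e. So it is also a best response, and it agrees with $g_i$ $m$-a.e. as well.

Since $\tilde g_i$ is $2\lambda$-Lipschitz, small Lipschitz perturbations of it are restricted only by the bounds $0$ and $1$. With $D_i=g_i^{-1/s}\in[1,\infty]$, the first variation gives
$$\nu_i\ge D_im\ \text{ on }\{g_i<1\},\qquad\nu_i\le D_im\ \text{ on }\{g_i>0\}. \tag{5.2}$$
Set $D_0=D_n=1$.

We use the optimality of $P$ as follows. Let $P'$ be a measure bounded by a multiple of $\chi P$. Let $\pi$ be a coupling of $(z_{i-1})_\#P'$ and $(z_{i+1})_\#P'$ that is optimal for the cost $d$. Let $v$ be a $1$-Lipschitz Kantorovich potential, so that $x\prec y$ holds $\pi$-a.e.

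A *competitor* is a measure $P''$ on triples $x\prec z\prec y$ with $z\in W_i$ and with the same end marginals as $\pi$. Exchanging a small multiple of $P'$ for $P''$ at level $i$, and gluing back the rest of the chains, does not increase $\int E\,dP$. Therefore
$$\int g_i(z)\,dP''\le\int g_i(z_i)\,dP'. \tag{5.3}$$

**2.** *A rough bound.* We claim that $D_i$ is bounded independently of $\lambda$, both $m$-a.e. and $\nu_i$-a.e. By (5.2) we may assume inductively that $\nu_{i-1}\le\Lambda m$. Constants in this step do not depend on $\lambda$ or on the number $\theta\in(0,1)$ below.

Let $U=\{g_i<\theta\}$, and let $P'$ be the restriction of $\chi P$ to $\{z_i\in U\}$. Then $(z_{i-1})_\#P'\le c\Lambda m$. By (5.2), $\nu':=(z_i)_\#P'\ge c^{-1}\theta^{-1/s}m$ on $U$.

We build a competitor, starting from $\pi$ and $x_0=x$. As long as $x_j\notin W_i$, let $x'$ be the point at distance $2\varepsilon\delta$ from $x_j$ on a geodesic to $y$. Apply Lemmas 2.2 and 4.2 to the laws of $x_j$ and $x'$, call the new midpoint $x_{j+1}$, and glue.

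Each step preserves $x\prec x_j\prec y$ and multiplies the density bound by $4^N$. It raises $v$ by $\varepsilon\delta$, and it changes $u$ by at most $\varepsilon\delta$. So the process cannot jump over $W_i$, and it stops there after at most $\operatorname{diam}C/(\varepsilon\delta)$ steps. The stopping point has a law $\nu''\le c'\Lambda m$.

If $\theta$ is small, then $\nu''\le\frac12\nu'$ on $U$. By (5.3),
$$0\ge\int(g_i-\theta)\,d(\nu''-\nu')\ge\tfrac12\int_U(\theta-g_i)\,d\nu' .$$
Thus $\nu_i(U)=m(U)=0$, which is the claim. In particular $\nu_i\le D_im$.

**3.** *The sharp inequality.* Put $w=(1+\eta/4)e^{-\kappa\delta^2/2}$ and $h=D_i^p=g_i^{-1/r}$, and let $J_\pm=Y_{i\pm1}/D_{i\pm1}(z_{i\pm1})$. We claim that
$$\int h(z_i)\,M(J_-,J_+)\,\chi\,dP\le\int_{W_i}hw\,dm+o(1). \tag{5.4}$$

Let $f=M(J_-,J_+)\,h(z_i)^{1+r}$, and put $P'=f\chi P$ and $J'_\pm=J_\pm/f$. By Step 2, $f$ and $J'_\pm$ are bounded above and away from zero, uniformly in $\lambda$. We have $(z_{i\pm1})_\#(J'_\pm P')\le m$, and $M(J_-',J_+')^q=g_i(z_i)$ holds $P'$-a.e. Attach the weights $J'_\pm$ to the two ends of $\pi$.

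The function $v-u$ is non-decreasing along $\prec$. Its increment from $x$ to $y$ has $\pi$-integral at most $\int E\,dP'=o(1)$. Put $\eta'=\eta/12$ and partition $\mathbb R$ into intervals of length $2\eta'\varepsilon\delta$. Call a pair $(x,y)$ *good* if its two values of $v-u$ lie in the same interval. For a suitable translate of the partition, the other pairs have mass $o(1)$. Give each of those any middle point in $W_i$ on a connecting geodesic.

To the good pairs of one interval, with centre $a$, apply Lemma 4.3 with $\eta'$ and $v-a-i\delta$, followed by Lemma 4.1(b) and (a). The new middle points lie in $W_i$, and their values of $v-u$ stay in that interval. So different intervals use disjoint sets of middle points.

We obtain a competitor $P''$ whose good part satisfies $z_\#(M(J_-',J_+')P''_{\rm good})\le wm$ on $W_i$. Since $M^q=\frac12(J_-'^{\,q}+J_+'^{\,q})$, its integral depends only on the end laws. Thus
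$$\int M^q\,dP''_{\rm good}=\int g_i\,dP'-o(1).$$
Young's inequality gives $hM\ge\frac1qM^q-(\frac1q-1)g_i$. Using (5.3) and $g_i\ge0$, we conclude that
$$\int_{W_i}hw\,dm\ \ge\ \int hM\,dP''_{\rm good}\ \ge\ \int g_i\,dP'-o(1).$$
This is (5.4).

**4.** *The maximum principle.* Now $c$ denotes constants independent of $p$ and $\lambda$. Evaluate $D_j$ at $z_j$, and put
$$Z_i=\int w(z_i)\,D_i^{p-1}Y_i\,\chi\,dP,\qquad\bar D=\max(D_{i-1},D_{i+1}).$$
Each $Z_i$ is finite by Step 2, and $Z_0,Z_n\le c$. From (5.1), (5.4) and (5.2),
$$(1+\tfrac\eta2)\int w(z_i)\frac{D_i^p}{\bar D}Y_i\,\chi\,dP\ \le\ \int_{W_i}wD_i^p\,dm+o(1)\ \le\ Z_i+c+o(1). \tag{5.5}$$

With $t=1+\eta/4$ we have $D_i^{p-1}\le tD_i^p/\bar D+t^{1-p}\bar D^{p-1}$. Hence
$$Z_i\le\frac{1+\eta/4}{1+\eta/2}\,\big(Z_i+c+o(1)\big)+c\,t^{1-p}(Z_{i-1}+Z_{i+1}).$$
For large $p$, and then large $\lambda$, this gives $Z_i\le\frac14(Z_{i-1}+Z_{i+1})+c$. So $\max_iZ_i\le c$. By (5.5), the density of $\nu_i$ has $L^p(m)$-norm at most $c^{1/p}$.

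Take a weak limit of $P$ as $\lambda\to\infty$, and then another as $p\to\infty$. The limit has the required properties. ∎

## 6. The sharp distortion coefficients

**Proposition 6.1.** Let $N\ge2$. If $X$ satisfies $\mathrm{Mid}(k,N')$ for all $N'>N$, then statement (iv) of Theorem 3.2 holds.

*Proof.* Fix $\mu_0=\rho_0m$ and $\mu_1=\rho_1m$. Let the compact set $C_0$ contain all geodesics between their supports. Let $R=\operatorname{diam}C_0$, and let $C$ be as in Section 5.

**1.** *Continuous coefficients.* Let $K\ge0$, and let $f\ge-K$ be continuous on $[0,1]$. For given boundary values $y_0,y_1\ge0$, define $y^j$ by
$$-(y^0)''+Ky^0=0,\qquad-(y^{j+1})''+Ky^{j+1}=(f+K)\,y^j .$$
By the maximum principle, $y^j$ is non-decreasing in $j$ and in $f$. Consequently
$$(y^j)''+fy^j\ge0. \tag{6.1}$$

Write $y^j=s_j^-y_0+s_j^+y_1$. The functions $s_j^\pm$ depend continuously on $f$. As $j\to\infty$ they increase to the distortion coefficients of $u''+fu=0$. Indeed, finite coefficients dominate the iterates, and a finite limit of the iterates solves the boundary value problem and is positive on $(0,1)$.

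Fix $N'>N$, an index $j$ and a continuous $\kappa_1<k$, and take $K\ge0$ with $K\ge-R^2\min_C\kappa_1$. With $f(t)=|\gamma|^2\kappa_1(\gamma_t)/(N'-1)$, define the continuous function
$$\mathcal J_t(\gamma,J_0,J_1)=\Big[(1-t)^{\frac1{N'}}(s_j^-)^{1-\frac1{N'}}J_0^{\frac1{N'}}+t^{\frac1{N'}}(s_j^+)^{1-\frac1{N'}}J_1^{\frac1{N'}}\Big]^{N'} .$$

It suffices to find an optimal plan with $(e_t)_\#(\mathcal J_t\Pi)\le m$ for all $t\in(0,1)$, where $J_i=1/\rho_i(\gamma_i)$. The joint laws of $(\gamma,J_0,J_1)$ form a compact set, and these inequalities are closed. So we can afterwards let $N'\downarrow N$, and then $j\to\infty$ and $\kappa_1\uparrow k$ by monotone convergence.

From now on we write $N$ for $N'$, so that $N>2$. Put $q=1/(N-1)$ and fix a continuous $\kappa$ with $\kappa_1<\kappa<k$.

**2.** *Preparing the ends.* Take any optimal plan and $\zeta>0$. Choose finitely many disjoint compact sets $A_l$, of total $\mu_0$-measure at least $1-\zeta$, on each of which $\rho_0$ is positive and varies by a factor of at most $1+\zeta$. Choose sets $B_l$ for $\rho_1$ in the same way, and discard the geodesics that do not join $\bigcup A_l$ to $\bigcup B_l$. Redefine $J_0=((1+\zeta)\sup_{A_l}\rho_0)^{-1}$ for $\gamma_0\in A_l$, and $J_1$ similarly.

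For each $l$, use Lemma 4.2 to replace a short initial segment of the geodesics that start in $A_l$. Do the same at the other end. For small times the pieces remain disjoint. So for small $\tau$ the new plan $\Pi$ satisfies $(e_t)_\#(J_0\Pi)\le m$ for $t\le2\tau$, and $(e_t)_\#(J_1\Pi)\le m$ for $t\ge1-2\tau$.

Rescale time so that $[\tau,1-\tau]$ becomes $[0,1]$. The geodesics are now defined on some $[-\theta,1+\theta]$, and
$$(e_t)_\#(J_0\Pi)\le m\ \text{ for }|t|\le\theta,\qquad(e_t)_\#(J_1\Pi)\le m\ \text{ for }|t-1|\le\theta. \tag{6.2}$$
Let $\ell$ denote the speed. Discard also the geodesics with $0<\ell<\ell_*$, where $\ell_*$ is so small that their mass is below $\zeta$.

We will find an optimal plan $Q$, with the same laws of $(\gamma_{-\theta},J_0)$ and $(\gamma_{1+\theta},J_1)$ as $\Pi$, such that
$$(e_t)_\#\big(\mathcal J_t(\gamma|_{[0,1]},J_0,J_1)\,Q\big)\le m\qquad\text{for }0<t<1. \tag{6.3}$$
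Letting $\tau,\zeta\to0$ then finishes the proof.

**3.** *Slices.* Let $\varphi_t$ be the Hopf–Lax evolution of a Kantorovich potential for $\mu_0,\mu_1$ [Vi, Chapter 7]. Thus
$$\varphi_t(y)-\varphi_s(x)\le\frac{d^2(x,y)}{2(t-s)}\qquad\text{for }s<t. \tag{6.4}$$
Call a geodesic on $[s,t]$ *calibrated* if its endpoints give equality. Let $\mathcal G$ be the compact set of calibrated geodesics on $[-\theta,1+\theta]$ between the two supports. Then $\Pi$ is concentrated on $\mathcal G$, and every measure on $\mathcal G$ is optimal.

By the equality case of the Cauchy–Schwarz inequality, a concatenation of calibrated geodesics is a calibrated geodesic. In particular, members of $\mathcal G$ that meet at an interior time have the same speed.

So the constant geodesics meet no others, and we leave them unchanged. For them $\mathcal J_t\le((1-t)J_0^{1/N}+tJ_1^{1/N})^N$. This bound is concave and $1$-homogeneous in $(J_0,J_1)$, so (6.3) follows from (6.2) and Jensen's inequality. From now on $\ell\ge\ell_*$.

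Put $a(\gamma)=\varphi_0(\gamma_0)$ and $S_a=\{\varphi_0\le a\}$. By (6.4), $d(\gamma_t,S_{a(\gamma)})=t\ell$ for $t\ge0$. The remark on concatenations also gives the following.

(†) Let $\gamma,\gamma'\in\mathcal G$ have the same $a$, with speeds $\ell,\ell'$. Suppose that a path of length $t'\ell'$ joins $\gamma_0$ to $\gamma'_{t'}$, where $t'>0$. Run through it at constant speed during $[0,t']$. It is then calibrated, so together with $\gamma|_{[-\theta,0]}$ and $\gamma'|_{[t',1+\theta]}$ it forms a member of $\mathcal G$. In particular $\ell=\ell'$.

On the compact set
$$Z=\{(t,\gamma_t):\gamma\in\mathcal G,\ \ell\ge\ell_*,\ 0\le t\le1+\theta/2\},$$
both $\ell$ and $a=\varphi_t(z)-t\ell^2/2$ are functions of $(t,z)$. The map $\Phi(t,z)=(a,z)$ is injective on $Z$: if $(t,z)$ and $(t',z)$ have the same $a$, then $t\ell=t'\ell'$, and (†) gives $t=t'$.

**4.** *The longitudinal factor.* For fixed $z$, the function $t\mapsto\varphi_t(z)$ is locally semiconcave, so it has a second order expansion at almost every $t$. At a point of $Z$, apply (6.4) between this point and the two ends of the geodesic. This gives smooth upper and lower barriers in $t$ with the common derivative $-\ell^2/2$.

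Hence $\ell$ and $a$ are Lipschitz in $t$ on each fibre of $Z$. Moreover, where the expansion exists, $\partial_t^2\varphi_t(z)=\ell^2H$ with
$$-\frac1{1+\theta-t}\le H\le\frac1{t+\theta}.$$
Put $L=(1-tH)^{-1}$. It is bounded above and away from zero, and $L=1+O(t)$. Since $\partial_ta=-\ell^2/L$, the one-dimensional area formula gives
$$\Phi_\#\big(\ell^2L^{-1}\,(dt\otimes m)|_Z\big)=(da\otimes m)|_{\Phi(Z)}. \tag{6.5}$$

Let $\gamma\in\mathcal G$ and $0\le t<t'$, and suppose that $L$ is defined at both $(t,\gamma_t)$ and $(t',\gamma_{t'})$. We claim that
$$L(t,\gamma_t)\ \ge\ 1-\frac t{t'}+\frac t{t'}\,L(t',\gamma_{t'}). \tag{6.6}$$
Let $H,H'$ be the values at the two points. Keep $\gamma_t$ and $\gamma_{t'}$ fixed in (6.4), and vary the two times in a direction $(b,b')$. The second order terms give
$$H'b'^2-Hb^2\le\frac{(b'-b)^2}{t'-t}.$$
Write $L(t',\gamma_{t'})=1+t'c$, and choose $b'=1+t'c$ and $b=1+tc>0$. Then $H'b'=c$, and the inequality becomes $Hb^2\ge cb$. Therefore $1-tH\le1/b$, which is (6.6).

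**5.** *Re-routing in each slice.* Fix $n$ and a small $\varepsilon$. Split $\Pi$ into finitely many parts, on each of which $\ell\in[\ell_0,(1+\varepsilon^2)\ell_0)$ for some $\ell_0\in[\ell_*,R]$. Consider one part, and put $\delta=\ell_0/n$ and $u_a=d(\cdot,S_a)-\varepsilon\delta$.

For each geodesic choose random times $t_\pm$, with $t_-\ell$ uniform in $[0,2\varepsilon\delta]$ and $t_+\ell$ uniform in $[\ell_0,\ell_0+2\varepsilon\delta]$. Call the resulting measure $P$, and set
$$z_0=\gamma_{t_-},\quad z_n=\gamma_{t_+},\quad L_-=L(t_-,z_0),\quad L_+=L(t_+,z_n),\quad Y_0=\frac{\ell J_0}{L_-},\quad Y_n=\frac{\ell J_1}{L_+}.$$
By (6.2) these are defined almost everywhere. The values $Y_0,Y_n$ lie in a compact interval $I\subset(0,\infty)$ that does not depend on $n$ or $\varepsilon$. From (6.2) and (6.5),
$$(a,z_i)_\#(2\varepsilon\delta\,Y_iP)\le da\otimes m\qquad\text{for }i=0,n .$$
Hence $2\varepsilon\delta P=\int P^a\,da$. For almost every $a$, the measure $P^a$, completed by intermediate points of $\gamma$, is an admissible $P^0$ in Proposition 5.1 with $u=u_a$.

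For any chain, let $f$ be the piecewise linear function with $f(i/n)=q\ell_0^2\kappa_1(z_i)$. Let $y=y^j$ be the function of Step 1 with boundary values $Y_0^q$ and $Y_n^q$, and put $Y_i=y(i/n)^{N-1}$. The functions $y$ are uniformly Lipschitz and bounded away from zero. So for chains with steps of length at most $2\delta$, (6.1) gives
$$\tfrac12\big(Y_{i-1}^q+Y_{i+1}^q\big)\ge\big(1-q\kappa_1(z_i)\delta^2/2-o(\delta^2)\big)\,Y_i^q ,$$
uniformly as $n\to\infty$. Since $\kappa_1<\kappa$, (5.1) holds for large $n$ with some $\eta>0$ that does not depend on $\varepsilon$.

For small $\varepsilon$, Proposition 5.1 provides measures $Q^a$, which we select measurably in $a$. Define $Q$ by $2\varepsilon\delta Q=\int Q^a\,da$. Glue $(\gamma|_{[-\theta,t_-]},J_0)$ back along $(a,z_0,Y_0)$, and $(\gamma|_{[t_+,1+\theta]},J_1)$ along $(a,z_n,Y_n)$. Join consecutive points of each chain by geodesics.

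By (†), the result is a member of $\mathcal G$ with speed in the same range. It passes through $z_i$ at time $t_i=d(z_i,S_a)/\ell$. Using (6.5) in the opposite direction, we get
$$(t_i,z_i)_\#\big(2\varepsilon\delta\,\ell^{-2}L(t_i,z_i)\,Y_i\,Q\big)\le dt\otimes m .$$

Different speed ranges occupy disjoint subsets of $Z$, so we may add these inequalities over all parts. We call the sum $Q$ again. All the $t_i$ lie in $[\frac i{n(1+\varepsilon^2)},\frac{i+2\varepsilon}n]$. Integrating over this interval gives
$$(z_i)_\#\big(\ell^{-1}L(t_i,z_i)\,Y_i\,Q\big)\le(1+\varepsilon^2)(1+n\varepsilon)\,m . \tag{6.7}$$

**6.** *Conclusion.* Let $t=i/n$. The law of $(t_i,z_i)$ is absolutely continuous with respect to $dt\otimes m$, so (6.6) applies $Q$-a.e. to the times $t_i$ and $t_+$. Since $L_-=1+O(\varepsilon)$, it gives $L(t_i,z_i)\ge(1-t)L_-+tL_+-O(\varepsilon)$.

Up to $O(\varepsilon)$, the weight in (6.7) is therefore at least
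$$\big((1-t)L_-+tL_+\big)\Big(s_j^-(J_0/L_-)^q+s_j^+(J_1/L_+)^q\Big)^{N-1}.$$
By Hölder's inequality this is at least
$$\Big[(1-t)^{\frac1N}(s_j^-)^{1-\frac1N}J_0^{\frac1N}+t^{\frac1N}(s_j^+)^{1-\frac1N}J_1^{\frac1N}\Big]^N .$$

Let $\varepsilon\to0$ and then $n\to\infty$. The piecewise linear functions $f$ converge uniformly to $q\ell^2\kappa_1(\gamma_\cdot)$. So a weak limit of the measures $Q$ satisfies (6.3). ∎

## 7. Dimension less than two

For $N<2$ the mean $M_{N-1}$ is not concave, and Lemma 4.1(b) does not apply. In this range the space turns out to be one-dimensional.

**Proposition 7.1.** Let $X$ satisfy $\mathrm{Mid}(k,N)$ with $1<N<2$. Then $X$ is a point, an interval or a circle, and statement (iv) of Theorem 3.2 holds.

*Proof.* **1.** By Proposition 6.1, $X$ satisfies $CD(k,2)$. Definition 3.1 with $\mu_1=\delta_x$ gives
$$m(\bar B_{s/2}(x))\ge2^{-N}e^{-O(s^2)}\,m(\bar B_s(x))$$
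for small $s$, locally uniformly in $x$. Hence measured tangent cones $Y$ exist at every point, and $\dim_HY\le N<2$. The rescaled curvature bounds are at least $-o(1)$ on bounded sets. So $Y$ satisfies $CD(0,2)$, by the usual stability argument ([St, Theorem 3.1], [Vi, Chapter 29]).

We use four known results.

- A $CD(0,2)$ space is doubling and supports a Poincaré inequality [Ra1].
- Such a space is covered, up to a null set, by charts in which the minimal weak upper gradient of a Lipschitz function is a norm of its differential [Ch].
- An $n$-dimensional chart pushes the measure forward to an absolutely continuous measure on $\mathbb R^n$ [DMR].
- A $CD(0,2)$ space with quadratic Cheeger energy that contains a line is isometric to a product $\mathbb R\times Y'$ [Gi].

By the third result, the charts of $Y$ have dimension at most one. Norms in dimension one are Euclidean, so the Cheeger energy of $Y$ is quadratic. If $Y$ contains a line, then $Y=\mathbb R\times Y'$ with $Y'$ geodesic, and $\dim_HY<2$ forces $Y=\mathbb R$.

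Suppose that an interior point $z$ of a geodesic $\gamma$ is the point of $\gamma$ nearest to some point off $\gamma$. A tangent cone at $z$ would then contain a line and a point at distance $1$ from it, which is impossible. So the interior of every nonconstant geodesic is open in $X$. It follows that $X$ is a point, an interval or a circle.

**2.** The case of a point is trivial. Otherwise we use arc length as a coordinate. By Lemma 4.2, $m$ has no atoms, and in the interior small translates of $m$ are locally bounded by a multiple of $m$. Averaging over translations shows that $m=h\,dx$ with $h$ locally bounded.

Apply Lemma 4.3 to the normalized restrictions of $m$ to the two outer intervals. Let $\varepsilon\to0$ and then $\eta\to0$. For $y=h^{1/(N-1)}$ and small $\delta$ we obtain
$$y(x)\ge\tfrac12\,e^{\frac{\kappa(x)\delta^2}{2(N-1)}}\big(y(x-\delta)+y(x+\delta)\big)\qquad\text{for a.e. }x .$$
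Hence $y''+\kappa y/(N-1)\le0$ as a distribution, for every continuous $\kappa<k$. So $y$ has a continuous representative in the interior, and by [Ke, Proposition 3.8]
$$y(\gamma_t)\ge\sigma^-_{N-1}\,y(\gamma_0)+\sigma^+_{N-1}\,y(\gamma_1).$$

Optimal transport is given by a monotone map $F$, after lifting to $\mathbb R$ in the case of a circle. With $F_t=(1-t)\,\mathrm{id}+tF$ we have
$$\rho_t(F_t)^{-1}=\frac{(1-t+tF')\,h(F_t)}{\rho_0h}.$$
Hölder's inequality, as in Step 6 of Proposition 6.1, gives $\rho_t(\gamma_t)J_t(\gamma)\le1$. This implies (1.2). ∎

This completes the proof of Theorem 3.2.

## 8. Tensorization property

**Theorem 8.1.** For $i=1,\dots,l$ let $(X_i,d_i,m_i)$ satisfy $CD(k_i,N_i)$ with $N_i\in[1,\infty)$. Then the product $(\prod X_i,(\sum d_i^2)^{1/2},\bigotimes m_i)$ satisfies $CD(k,\sum N_i)$, where $k(x)=\min_ik_i(x_i)$.

For random variables, $\mathsf E(\cdot)$ denotes the Boltzmann entropy of their joint law relative to the corresponding product of reference measures. We need an entropic analogue of Hadamard's determinant inequality.

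**Lemma 8.2.** Let $\mu,\nu$ be compactly supported probability measures of finite entropy on $X_1\times X_2$, and let $c_1,c_2$ be continuous. Then some optimal coupling $(x,z)$ for the cost $c_1(x_1,z_1)+c_2(x_2,z_2)$ satisfies
$$\mathsf E(x_1,z_2)+\mathsf E(z_1,x_2)\le\mathsf E(x)+\mathsf E(z).$$

*Proof.* Minimize the cost plus $\varepsilon\,\mathsf E(x,z)$ among couplings. Making $x_1$ and $z_2$ conditionally independent given $(z_1,x_2)$ preserves the marginals and the cost, and does not increase the entropy. The same is true with the indices exchanged. So the minimizer satisfies
$$\mathsf E(x,z)=\mathsf E(x,z_1)+\mathsf E(x_2,z)-\mathsf E(z_1,x_2)=\mathsf E(x,z_2)+\mathsf E(x_1,z)-\mathsf E(x_1,z_2).$$
Non-negativity of conditional mutual information gives
$$\mathsf E(x,z)+\mathsf E(x)\ge\mathsf E(x,z_1)+\mathsf E(x,z_2),\qquad\mathsf E(x,z)+\mathsf E(z)\ge\mathsf E(x_1,z)+\mathsf E(x_2,z).$$
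Adding these proves the inequality for the minimizer.

Couplings of finite entropy are weakly dense, by block approximation. So limit points of the minimizers as $\varepsilon\to0$ are optimal. The inequality passes to them by lower semi-continuity. ∎

*Proof of Theorem 8.1.* By induction we may take $l=2$. Since $N_1+N_2\ge2$, Proposition 6.1 reduces the claim to $\mathrm{Mid}(k,N)$ for $N>N_1+N_2$. After increasing the $N_i$, we may assume that $N_i>1$ and $N=N_1+N_2$.

**1.** Fix closed balls $C_i\subset X_i$, and larger closed balls $K_i$ that contain all geodesics with ends in $C_i$. Let $\kappa_i<k_i$ be continuous. By comparison with constant curvature there is a continuous increasing $\omega$ with $\omega(0)=0$ such that, for geodesics in $K_i$,
$$2\tau^\pm_{N_i}(\tfrac12,\gamma)\ge e^{\Theta_i(\gamma_{1/2},|\gamma|)/N_i},\qquad\Theta_i(z,\ell)=\kappa_i(z)\ell^2/8-\omega(\ell)\ell^2 .$$
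Put $\mathsf h(b)=b\log(2b)+(1-b)\log(2-2b)$. Then
$$\log M_p(\alpha,\beta)=\max_{b\in[0,1]}\big[(1-b)\log\alpha+b\log\beta-p\,\mathsf h(b)\big]. \tag{8.1}$$

By Jensen's inequality, (1.2) implies $\mathsf E(\gamma_{1/2})\le-\int\log J_{1/2}\,d\Pi$. So by Theorem 3.2, any two measures of finite entropy on $C_i$ have an optimal plan with
$$\mathsf E(\gamma_{1/2})+\int\Theta_i\,d\Pi\le(1-b)\,\mathsf E(\gamma_0)+b\,\mathsf E(\gamma_1)+N_i\,\mathsf h(b). \tag{8.2}$$

**2.** Fix $b$, and measures $\mu_0,\mu_1$ of finite entropy on $C_1\times C_2$. For $\lambda>0$ put
$$c_i(x_i,z_i)=2\lambda d_i^2(x_i,z_i)+\tfrac12\Theta_i\big(z_i,2d_i(x_i,z_i)\big).$$
Among probability measures on $K_1\times K_2$, let $\nu$ minimize its entropy plus the transport costs for $c_1+c_2$ from $\mu_0$ and from $\mu_1$. Choose optimal couplings $(x,z)$ and $(y,z)$ by Lemma 8.2, and glue them. Let $\vartheta_i$ be the expectation of the two $\Theta_i$-terms in these costs.

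Conditionally on $z_2$, apply (8.2) to the laws of $x_1$ and $y_1$. This produces a new midpoint $z_1'$. Glue $x_2$ back along $(x_1,z_2)$, and $y_2$ along $(y_1,z_2)$. The $c_2$-costs are unchanged. The $\lambda$-part of the $c_1$-costs does not increase, because $d_1^2(x_1,y_1)\le2d_1^2(x_1,z_1)+2d_1^2(z_1,y_1)$.

The minimality of $\nu$ and the chain rule for the entropy give
$$\mathsf E(z)+\vartheta_1\le(1-b)\,\mathsf E(x_1,z_2)+b\,\mathsf E(y_1,z_2)+N_1\mathsf h(b).$$
Add the corresponding inequality for the second factor, use Lemma 8.2, and cancel the finite term $\mathsf E(z)$. We get
$$\mathsf E(z)+\vartheta_1+\vartheta_2\le(1-b)\,\mathsf E(x)+b\,\mathsf E(y)+N\,\mathsf h(b).$$

Let $\lambda\to\infty$. Comparing $\nu$ with approximate midpoints of finite entropy, we see that limit points of $(x,z,y)$ come from optimal plans. Hence (8.2) holds on the product, with $\Theta_1+\Theta_2$ and $N$. For $b=0$ it extends to arbitrary $\mu_1$ by approximation.

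**3.** Given a continuous $\kappa<k$, choose the $\kappa_i$ so that $\min(\kappa_1,\kappa_2)>\kappa$ on $K_1\times K_2$. Then $\Theta_1+\Theta_2\ge\kappa(\gamma_{1/2})|\gamma|^2/8$ for all sufficiently short geodesics. For $\mu_0,\mu_1$ and $h$ as in Definition 3.1, Jensen's inequality and Step 2 give
$$\log\int h\,dm\ \ge\ \int\log h\,d\mu_{1/2}-\mathsf E(\gamma_{1/2})\ \ge\ (1-b)\log\alpha+b\log\beta-N\,\mathsf h(b).$$
Take the maximizing $b$ in (8.1), which is $b=0$ if $\beta=0$. This proves $\mathrm{Mid}(k,N)$. ∎

## 9. Globalization of the curvature-dimension condition

Recall that $X$ is *essentially non-branching* if every optimal plan between absolutely continuous measures is concentrated on a set of geodesics no two of which share an initial segment.

**Theorem 9.1.** Let $X$ be proper, geodesic and essentially non-branching, and let $N\in(1,\infty)$. Then $CD^*_{loc}(k,N)$, $CD_{loc}(k,N)$ and $CD(k,N)$ are equivalent.

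*Proof.* Assume $CD^*_{loc}(k,N)$. By Theorem 3.2 and Step 2 of the proof of (ii)⇒(iii), it suffices to prove (3.1) for $r$-short pairs on a compact set $C$. Choose $r$ so that the local condition holds on every ball of radius $3r$ centred in $C$.

Take an optimal plan between absolutely continuous measures that starts in $C$. Split its part with $|\gamma|<2r$ according to a finite partition of the starting points into sets of diameter at most $r$. Replace each piece by the plan that the local condition provides. The resulting plan is still optimal.

The midpoint measures of the new pieces are mutually singular. Otherwise we could attach the same second halves to first halves taken from two different pieces. Reversing time would give an optimal plan between absolutely continuous measures that violates essential non-branching.

So the inequalities for the pieces add up. If $\beta>0$, the pieces exhaust the plan, and we obtain (3.1). If $\beta=0$, approximate $\mu_1$ by absolutely continuous measures. The mass of $\{|\gamma|\ge2r\}$ tends to zero because the limit pair is $r$-short, and (3.1) follows by semi-continuity. ∎

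## References

[BS] K. Bacher, K.-T. Sturm, *Localization and tensorization properties of the curvature-dimension condition for metric measure spaces*, J. Funct. Anal. 259 (2010).

[CNR] E. Caputo, F. Nobili, T. Rossi, *Comparison estimates on nonsmooth spaces with integrable Ricci lower bounds via localization*, arXiv:2509.22514.

[Ca] F. Cavalletti, *Decomposition of geodesics in the Wasserstein space and the globalization problem*, Geom. Funct. Anal. 24 (2014).

[CMi] F. Cavalletti, E. Milman, *The globalization theorem for the curvature-dimension condition*, Invent. Math. 226 (2021).

[CMo] F. Cavalletti, A. Mondino, *Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds*, Invent. Math. 208 (2017).

[CS] F. Cavalletti, K.-T. Sturm, *Local curvature-dimension condition implies measure-contraction property*, J. Funct. Anal. 262 (2012).

[Ch] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).

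[DMR] G. De Philippis, A. Marchese, F. Rindler, *On a conjecture of Cheeger*, in: Measure Theory in Non-Smooth Spaces, De Gruyter, 2017.

[DS] Q. Deng, K.-T. Sturm, *Localization and tensorization properties of the curvature-dimension condition for metric measure spaces, II*, J. Funct. Anal. 260 (2011).

[Gi] N. Gigli, *The splitting theorem in non-smooth context*, arXiv:1302.5555.

[Gl] I. L. Glicksberg, *A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points*, Proc. Amer. Math. Soc. 3 (1952).

[Ke] C. Ketterer, *On the geometry of metric measure spaces with variable curvature bounds*, J. Geom. Anal. 27 (2017). Numbering as in arXiv:1506.03279.

[Ke2] C. Ketterer, *Evolution variational inequality and Wasserstein control in variable curvature context*, arXiv:1509.02178.

[Li] Z. Li, *The globalization theorem for CD(K,N) on locally finite spaces*, Ann. Mat. Pura Appl. 203 (2024).

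[LV] J. Lott, C. Villani, *Ricci curvature for metric-measure spaces via optimal transport*, Ann. of Math. 169 (2009).

[Ma] M. Magnabosco, *Examples of CD(0,N) spaces with non-constant dimension*, Ann. Sc. Norm. Super. Pisa Cl. Sci.

[MPR] M. Magnabosco, L. Portinale, T. Rossi, *The strong Brunn–Minkowski inequality and its equivalence with the CD condition*, arXiv:2210.01494.

[Ra1] T. Rajala, *Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm*, J. Funct. Anal. 263 (2012).

[Ra2] T. Rajala, *Improved geodesics for the reduced curvature-dimension condition in branching metric spaces*, Discrete Contin. Dyn. Syst. 33 (2013).

[Ra3] T. Rajala, *Failure of the local-to-global property for CD(K,N) spaces*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016).

[St] K.-T. Sturm, *On the geometry of metric measure spaces. II*, Acta Math. 196 (2006).

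[Vi] C. Villani, *Optimal Transport, Old and New*, Springer, 2009.
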